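\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Restricted projections and polynomial Wolff axioms in $\F_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-0.7in}

\begin{abstract}
We solve the restricted projection problem over prime fields for every polynomial family of linear maps, in all dimensions and ranks: the only obstructions are linear subspaces. More generally, we determine up to a constant factor the average size of the image of any set under any polynomial family of maps. The proof rests on a Kakeya estimate that is also valid in characteristic zero. It shows that the polynomial Wolff axioms imply the Kakeya bound in $\F_p^n$ for every $n$.
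\end{abstract}

\section{Introduction}

Let $p$ be a prime and let $n,m,s,d\geq1$. Consider an $m\times n$ matrix $\pi_t$ whose entries are polynomials over $\F_p$, of degree at most $d$, in a parameter $t=(t_1,\ldots,t_s)$. We ask how small the image $\pi_t(A)$ of a set $A\subseteq\F_p^n$ of given size can be, for most values of $t$.

The model for this question is Marstrand's theorem \cite{Mar}, by which a typical orthogonal projection loses no more dimension than it must. Gan, Guo and Wang \cite{GGW} showed that it is enough to use the projections onto the osculating spaces of a nondegenerate curve in $\R^n$. Motivated by homogeneous dynamics, Johnsrude and Lin \cite{JL} proved the corresponding theorem for the moment curve in $\Q_p^n$. Both proofs use decoupling, and through it the symmetries of the moment curve.

General families are much less well understood. J\"arvenp\"a\"a, J\"arvenp\"a\"a and Keleti \cite{JJK} found the best bounds available without curvature assumptions, and Du \cite{Du} studied general families by polynomial partitioning. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} treated generic surfaces in the Grassmannian $G(4,2)$, as well as measures that avoid Schubert cycles at every scale. For polynomial evaluation maps over $\Q_p$, Lou \cite{Lou} showed that a typical image is as large as any particular one. The natural hope is that a family can fail Marstrand's theorem only because it fails on a linear subspace.

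We prove this, with the exact size of the failure, over the residue field of $\Q_p$. This is the first scale $\delta=1/p$ of the $p$-adic problem, and our constants do not depend on $p$. The constants in \cite{JL} are large powers of $p$, so that paper gives no information at this scale. For a subspace $W\subseteq\F_p^n$, let $\rk W$ be the rank of $\pi_t|_W$ over the field $\F_p(t)$, and put
\begin{equation}\label{phi}
\phi(\alpha)=\min_{W\subseteq\F_p^n}\big(\rk W+\max(\alpha-\dim W,0)\big),\qquad 0\leq\alpha\leq n.
\end{equation}

\begin{theorem}\label{mainthm}
There is $c=c(n,m,s,d)>0$ with the following property. Let $A\subseteq\F_p^n$ have $p^\alpha\geq1$ elements, and let $0<\lambda\leq1$. Then
\begin{equation}\label{mainbound}
\#\pi_t(A)\geq c\,\lambda^{s+m-1}p^{\phi(\alpha)}
\end{equation}
for all but at most $\lambda p^s$ values of $t\in\F_p^s$. Conversely, some set $A'$ with $\#A'=\#A$ satisfies $\#\pi_t(A')\leq2p^{\phi(\alpha)}$ for every $t$.
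\end{theorem}

In particular, if $\rk W=\min(\dim W,m)$ for every subspace, then every set has typical image of size comparable to $\min(\#A,p^m)$. Here are three examples. In the first two, $\F_p^n$ is the space of polynomials $f$ of degree less than $n$, and $m\leq n<p$.

For $\pi_tf=(f(t),f'(t),\ldots,f^{(m-1)}(t))$, the family of \cite{JL}, we have $\phi(\alpha)=\min(\alpha,m)$. To see this, take elements of $W$ with distinct degrees; the leading coefficient of their Wronskian is a nonzero multiple of a Vandermonde determinant. This case is essentially due to Kalev and Ta-Shma \cite{KT}, with explicit constants. The same computation gives $\phi(\alpha)=\min(\alpha,m)$ for $\pi_tf=(f(t),f(\omega t),\ldots,f(\omega^{m-1}t))$ when $\omega$ has multiplicative order at least $n$. For $\pi_t(x,y)=x+ty$ on $\F_p^m\times\F_p^m$, we get $\phi(\alpha)=\min_{0\leq j\leq m}(j+\max(\alpha-2j,0))$, the exponent in R.~Oberlin's theorem on unions of lines \cite{Obe}.

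The following conventions are in force throughout:
\begin{itemize}
\item $\A^n$ is affine space over an algebraic closure of the field in use, and a \emph{variety} is an irreducible Zariski closed subset of an affine space;
\item the degree of a closed set is the sum of the degrees of its irreducible components;
\item $V(\cS)$ is the common zero set of a collection $\cS$ of polynomials;
\item $\ell=s+m$, and points of $\A^\ell$ are written $z=(t,y)$ with $t\in\A^s$ and $y\in\A^m$;
\item a \emph{graph} is a set $\Gamma_f=\{(t,f(t)):t\in\A^s\}$, where $f:\A^s\to\A^m$ is a polynomial map of degree at most $d$;
\item $C$ denotes a constant depending only on $n,m,s,d$, and never on the field.
\end{itemize}

Theorem \ref{mainthm} comes from a stronger statement, which allows nonlinear maps and applies to each set individually. Let $\Phi:\A^n\times\A^s\to\A^m$ be a polynomial map over $\F_p$ of degree at most $d$. For a variety $X\subseteq\A^n$, define
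\[
\Sigma(X)=\overline{\{(t,\Phi(x,t)):t\in\A^s,\ x\in X\}},\qquad \rho(X)=\dim\Sigma(X)-s.
\]
Thus $\rho(X)$ is the dimension of $\Phi(X,t)$ for general $t$.

\begin{theorem}\label{proj}
Let $A\subseteq\F_p^n$, $E\subseteq\F_p^{s+m}$ and $0<\lambda\leq1$. Suppose that, for each $x\in A$, we have $(t,\Phi(x,t))\in E$ for at least $\lambda p^s$ values of $t\in\F_p^s$. Then $A$ is covered by a family $\mathcal X$ of varieties of degree at most $C$ such that
\begin{equation}\label{cover}
\sum_{X\in\mathcal X}p^{s+\rho(X)}\leq C\lambda^{-s-m}\,\#E.
\end{equation}
Consequently, for every $A\subseteq\F_p^n$,
\begin{equation}\label{twosided}
\frac1{p^s}\sum_{t\in\F_p^s}\#\Phi(A,t)\ \asymp\ \min_{\mathcal X}\sum_{X\in\mathcal X}p^{\rho(X)}.
\end{equation}
The minimum is over covers of $A$ by varieties of degree at most $C$, and the implied constants depend only on $n,m,s,d$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthm} from Theorem \ref{proj}]
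Let $T$ be the set of $t$ for which \eqref{mainbound} fails, and suppose that $\#T=\lambda'p^s$ with $\lambda'>\lambda$. The set $E=\{(t,\pi_tx):t\in T,\ x\in A\}$ has at most $c(\lambda')^{s+m}p^{s+\phi(\alpha)}$ elements. Theorem \ref{proj}, applied to $\Phi(x,t)=\pi_tx$ with density $\lambda'$, covers $A$ by varieties of bounded degree with
\[
\sum_Xp^{\rho(X)}\leq Cc\,p^{\phi(\alpha)}.
\]
For each $X$ that meets $A$, Lemma \ref{tangent} provides a subspace $W\subseteq\F_p^n$ with $\rk W\leq\rho(X)$ and $\#(X\cap\F_p^n)\leq Cp^{\dim W}$. By \eqref{phi},
\[
\#(A\cap X)\leq Cp^{\alpha-\max(\alpha-\dim W,0)}\leq Cp^{\alpha+\rho(X)-\phi(\alpha)}.
\]
Summing over $X$ gives $p^\alpha\leq C^2c\,p^\alpha$, which is false for small $c$.

For the converse, let $W$ attain the minimum in \eqref{phi}. Choose $A'$ inside a union of $\lceil p^{\alpha-\dim W}\rceil$ cosets of $W$. The image of each coset has at most $p^{\rk W}$ elements, for every $t$.
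\end{proof}

The same method settles a question about lines. Guth and Zahl \cite{GZ1} introduced the \emph{polynomial Wolff axioms}, which ask that a family of tubes not concentrate in any semialgebraic set of bounded complexity, and conjectured that they imply the Kakeya bound. We prove the discrete form of this conjecture in every dimension.

\begin{theorem}[Polynomial Wolff axioms]\label{wolff}
For each $n\geq2$ there is $C=C(n)$ such that the following holds. Let $N\geq1$, and let $F$ be a field whose characteristic is zero or at least $N$. Let $\mathcal L$ be a finite set of lines in $F^n$ such that every variety $Y$ of degree at most $C$ contains at most $KN^{\dim Y-1}$ of them. If $E\subseteq F^n$ contains at least $N$ points of each line of $\mathcal L$, then
\[
\#E\geq\frac{N\,\#\mathcal L}{CK}.
\]
\end{theorem}

Taking $F=\F_p$ and $N=p$, we see that $p^{n-1}$ lines obeying these axioms fill a positive proportion of $\F_p^n$. For lines in distinct directions this is Dvir's theorem \cite{Dvir}; see also \cite{EOT}. For $n=3$, where it suffices to test planes, the case $\#\mathcal L=N^2$ was conjectured by Bourgain. It was proved by Guth and Katz \cite{GK1} over $\R$, and by Ellenberg and Hablicsek \cite{EH} in positive characteristic; see also Koll\'ar \cite{Kol}. There are related results for curves in three dimensions \cite{GZ2} and for lines in $\R^4$ \cite{SS}. From dimension four on, linear varieties no longer suffice \cite{Tao}. Walsh \cite{Wal} proved incidence bounds in all dimensions and over all fields, in terms of concentration on varieties of \emph{arbitrary} degree. The point of Theorem \ref{wolff} is that the degree is bounded. To our knowledge this is new for general $n$, in characteristic zero as well.

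\begin{proof}[Proof of Theorem \ref{wolff}, assuming Theorem \ref{kakeya}]
We may assume that $E$ is finite. After permuting coordinates, at least $\#\mathcal L/n$ of the lines are graphs with $s=d=1$ and $m=n-1$. They are $N$-rich for $E$ in the sense of Section \ref{reduction}. If $\cY$ is the cover given by Theorem \ref{kakeya}, then
\[
\frac{\#\mathcal L}{n}\leq\frac KN\sum_{Y\in\cY}N^{\dim Y}\leq\frac{CK}{N}\,\#E.\qedhere
\]
\end{proof}

\begin{remark}
We do not prove the Hausdorff dimension version of Theorem \ref{mainthm} in $\Q_p^n$ or $\R^n$. By expanding in powers of $T$, Theorem \ref{proj} does apply over the rings $\F_p[T]/(T^k)$, that is, to the field $\F_p((T))$ at scale $p^{-k}$. The constant then depends on $k$. Our constants come from a compactness argument, and we have not made them explicit.
\end{remark}

The paper is arranged as follows. Section \ref{reduction} states a Kakeya estimate for polynomial graphs and derives Theorem \ref{proj} from it. Section \ref{viaflec} deduces that estimate from a higher-dimensional version of the flecnode theorem of Monge, Salmon and Cayley. The flecnode theorem is proved in Section \ref{flecsection}, using a deformation lemma. Appendix A collects facts about varieties of bounded degree, and Appendix B proves the deformation lemma.

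\section{Reduction to a Kakeya estimate}\label{reduction}

In this section we pass from projections to unions of graphs. Let $F$ be a field and let $N>0$. Call a set $S\subseteq F^s$ \emph{$N$-thick} if no nonzero polynomial of degree less than $N$ vanishes on it. By linear algebra, this property is unchanged by extending $F$. We will use three facts.
\begin{enumerate}[label=(T\arabic*)]
\item If $s=1$, then $S$ is $N$-thick exactly when $\#S\geq N$.
\item A subset of $\F_p^s$ with at least $\lambda p^s$ elements is $\lambda p$-thick. This is the Schwartz--Zippel lemma: a nonzero polynomial of degree $k$ has at most $kp^{s-1}$ zeros in $\F_p^s$.
\item If $S$ is $N$-thick and $G\neq0$ has degree at most $N/2$, then $S\setminus V(G)$ is $N/2$-thick. Indeed, if $H$ vanishes on this set, then $GH$ vanishes on $S$.
\end{enumerate}
Given $E\subseteq F^\ell$, we say that a graph $\Gamma_f$ is \emph{$N$-rich for $E$} if the set $\{t:(t,f(t))\in E\}$ is $N$-thick.

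\begin{theorem}[Kakeya estimate]\label{kakeya}
There is $C=C(s,m,d)$ such that the following holds. Let $N>0$, let $F$ be a field whose characteristic is zero or at least $N$, and let $E\subseteq F^\ell$ be finite. Then there is a finite family $\cY$ of varieties of degree at most $C$ such that every graph that is $N$-rich for $E$ lies in a member of $\cY$, and
\[
\sum_{Y\in\cY}N^{\dim Y}\leq C\,\#E.
\]
\end{theorem}

\begin{remark}
The hypothesis on the characteristic cannot be dropped, as is familiar from \cite{MT,EH}. The Hermitian surface over $\F_{p^2}$ is irreducible of degree $p+1$. It has about $p^5$ points and about $p^4$ lines, each containing $N=p^2$ points. For large $p$, a surface of bounded degree contains only $O(p)$ of these lines. Hence every cover as above has $\sum N^{\dim Y}\gtrsim p^6$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{proj} assuming Theorem \ref{kakeya}]
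Put $N=\lambda p\leq p$, and write $\Gamma_x$ for the graph of $\Phi(x,\cdot)$. By (T2), $\Gamma_x$ is $N$-rich for $E$ whenever $x\in A$. Let $\cY$ be given by Theorem \ref{kakeya}, and for $Y\in\cY$ set
\[
X_Y=\{x\in\A^n:\Gamma_x\subseteq Y\}.
\]
These sets cover $A$. By Lemma \ref{degrees}(b), $Y$ is cut out by polynomials $h$ of bounded degree. Then $X_Y$ is cut out by the coefficients of the polynomials $t\mapsto h(t,\Phi(x,t))$. By Lemma \ref{degrees}(a), it has bounded degree, and so boundedly many components. Each component $X$ satisfies $\Sigma(X)\subseteq Y$, whence $s+\rho(X)\leq\dim Y$. Let $\mathcal X$ consist of all these components. Then
\[
\sum_{X\in\mathcal X}p^{s+\rho(X)}\leq C\sum_{Y\in\cY}p^{\dim Y}\leq C\lambda^{-\ell}\sum_{Y\in\cY}N^{\dim Y},
\]
and \eqref{cover} follows.

Now take $\lambda=1$ and $E=\{(t,\Phi(x,t)):t\in\F_p^s,\ x\in A\}$, so that $\#E=\sum_t\#\Phi(A,t)$. Then \eqref{cover} is one half of \eqref{twosided}. For the other half, any cover $\mathcal X$ of $A$ by varieties of bounded degree gives $E\subseteq\bigcup_X\Sigma(X)$. By Lemma \ref{degrees}(c) and (d), $\Sigma(X)$ contains at most $Cp^{s+\rho(X)}$ points of $\F_p^\ell$.
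\end{proof}

\section{Kakeya estimate via flecnodes}\label{viaflec}

As in \cite{Dvir}, a small set $E$ lies in a hypersurface whose degree is a small multiple of $N$, and this hypersurface contains every rich graph. The difficulty is that its degree is unbounded. For lines in three dimensions, one overcomes this with the flecnode polynomial \cite{GK2,Kol}. A surface that is not ruled contains few lines, and apart from planes and quadrics, a ruled surface has only one ruling through a general point.

The next proposition plays this role in general. It sorts the graphs in a hypersurface into varieties of bounded degree, in such a way that the variety can be read off, up to boundedly many choices, from almost any point of the graph.

\begin{proposition}[Flecnode theorem]\label{flecnode}
There is $C_1=C_1(s,m,d)$ with the following property. Let $D\geq1$, and let $F$ be algebraically closed, of characteristic zero or greater than $C_1D$. Let $P\in F[z]$ be a nonzero polynomial of degree at most $D$. Then one can attach to each point $e\in\A^\ell$ a set $\cY(e)$ of at most $C_1$ proper subvarieties of $\A^\ell$, each of degree at most $C_1$, so that the following holds.

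For every graph $\Gamma_f\subseteq V(P)$, there are a variety $Y_f\supseteq\Gamma_f$ and a nonzero polynomial $G_f\in F[t]$ of degree at most $C_1D$ such that
\[
Y_f\in\cY(t,f(t))\qquad\text{whenever }G_f(t)\neq0.
\]
\end{proposition}

We first show that this implies the Kakeya estimate.

\begin{proof}[Proof of Theorem \ref{kakeya} using Proposition \ref{flecnode}]
We may assume that $F$ is algebraically closed. We prove the following statement by induction on $j\in\{0,\ldots,m\}$.
\begin{quote}
Let $Y_0\subseteq\A^\ell$ be a variety of dimension $s+j$ and degree at most $\Delta$. Then the conclusion of the theorem holds for the $N$-rich graphs contained in $Y_0$, with a constant depending only on $s,m,d,\Delta$.
\end{quote}
The theorem is the case $Y_0=\A^\ell$. Let $C_1\geq d$ be valid in Proposition \ref{flecnode} for all target dimensions $1,\ldots,m$, and put $\eps=1/(4\ell C_1)$.

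We may assume that $Y_0$ contains an $N$-rich graph, so that $E$ is nonempty. If $\#E\geq(\eps N)^{s+j}$, we take $\cY=\{Y_0\}$. Suppose then that
\[
1\leq\#E<(\eps N)^{s+j}.
\]
Since $Y_0$ contains a graph, the functions $t_1,\ldots,t_s$ are algebraically independent on it. Complete them to a transcendence basis using $j$ of the coordinates $y_i$. The corresponding coordinate projection $\pr:\A^\ell\to\A^{s+j}$ is dominant on $Y_0$, and it takes graphs to graphs.

There are more than $\#E$ monomials in $s+j$ variables with all exponents at most $\eps N$. Hence there is a nonzero polynomial $P$ that vanishes on $\pr(E)$ and has degree at most $D=\ell\eps N$. Note that $D\geq1$ and $dD\leq C_1D=N/4$. If $\Gamma_f$ is $N$-rich, then $P(\pr(t,f(t)))$ has degree less than $N$ and vanishes on an $N$-thick set. Therefore
\[
\pr(\Gamma_f)\subseteq V(P).
\]
When $j=0$ this is impossible, which proves the base case.

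Let $j\geq1$, and apply Proposition \ref{flecnode} to $P$ on $\A^{s+j}$. For $e\in E$, let $\cY^*(e)$ be the set of all irreducible components of the sets
\[
Y_0\cap\pr^{-1}(Y'),\qquad Y'\in\cY(\pr e).
\]
By Lemma \ref{degrees}(a), $\cY^*(e)$ has at most $\Delta C_1^2$ members, each of degree at most $\Delta C_1$. They have dimension less than $s+j$, because $Y'$ is proper and $\pr$ is dominant on $Y_0$. For a variety $Y$, put $E_Y=\{e\in E:Y\in\cY^*(e)\}$. Then
\begin{equation}\label{overlap}
\sum_Y\#E_Y\leq\Delta C_1^2\,\#E.
\end{equation}

Let $\Gamma_f\subseteq Y_0$ be $N$-rich for $E$. The proposition attaches to the graph $\pr(\Gamma_f)$ a variety $Y'$ and a polynomial $G$ of degree at most $N/4$. Let $Y$ be a component of $Y_0\cap\pr^{-1}(Y')$ that contains $\Gamma_f$. Every point $(t,f(t))\in E$ with $G(t)\neq0$ belongs to $E_Y$. By (T3), $\Gamma_f$ is $N/2$-rich for $E_Y$.

Now apply the inductive hypothesis to each variety $Y$ arising in this way, with $E_Y$ and $N/2$ in place of $E$ and $N$. The union $\cY$ of the resulting families covers all the $N$-rich graphs in $Y_0$. It satisfies
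\[
\sum_{Y''\in\cY}N^{\dim Y''}\leq2^\ell\sum_{Y''\in\cY}(N/2)^{\dim Y''}\leq C(\Delta)\sum_Y\#E_Y.
\]
Together with \eqref{overlap}, this closes the induction.
\end{proof}

\section{The flecnode theorem for polynomial graphs}\label{flecsection}

This section proves Proposition \ref{flecnode}. The argument has two parts. First, we add equations built from the derivatives of $P$ until the given graph can be deformed, to high order, in every direction inside their common zero set. Second, we show that a polynomial of bounded degree which vanishes to high order on this zero set at one point of the graph must do so along the entire graph.

The second part adapts an idea from Nadel's proof that Fano manifolds of Picard number one have bounded degree \cite{Nad}. The extraction of a common component from an increasing chain of zero sets is modeled on Faltings's product theorem \cite{Fal} and on \cite{EKL}.

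For $R\in F[z]$ and an integer $r\geq1$, let $\cB_r(R)$ be the set of all polynomials of the form
\[
H\big(z,(\partial^\gamma R)_{|\gamma|\leq r}\big),
\]
where $H$ has degree at most $r$ and integer coefficients of absolute value at most $r$. The size of $\cB_r(R)$ is bounded in terms of $r$ and $\ell$. If $\deg R\leq D$ and $D\geq1$, its members have degree at most $rD$.

The first part of the argument is the following lemma, proved in Appendix B.

\begin{lemma}[Deformation lemma]\label{deform}
Given $s,m,d$ and an integer $\mu_0\geq2$, there is $r$ such that the following holds. Let $D\geq1$, and let $F$ have characteristic zero or greater than $rD$. Let $R\in F[z]$ have degree at most $D$. Let $\Gamma_f$ be a graph defined over $F$ on which $R$ vanishes identically but $\nabla R$ does not.

Then there are an integer $1\leq c\leq m$, polynomials $Q_1,\ldots,Q_c\in\cB_r(R)$, and a polynomial map $g(t,\sigma)$ from $\A^s\times\A^{m-c}$ to $\A^m$, such that:
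\begin{enumerate}[label=(\roman*)]
\item $g$ has degree at most $d$ in $t$, and $g(t,0)=f(t)$;
\item each $Q_i(t,g(t,\sigma))$ lies in the ideal $(\sigma)^{\mu_0}$ of $F[t,\sigma]$;
\item the matrices $\big(\nabla_yQ_i(t,f(t))\big)_{i\leq c}$ and $\partial_\sigma g(t,0)$ have ranks $c$ and $m-c$ over $F(t)$.
\end{enumerate}
When $c=m$ there are no variables $\sigma$, and $(\sigma)$ is the zero ideal.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{flecnode}]
Choose an integer $k$ so large that, with $\mu_0=(\ell+2)kd$,
\begin{equation}\label{choosek}
\binom{k+\ell}{\ell}>\mu_0^{\ell-1}.
\end{equation}
This is possible because the left side grows like $k^\ell$. Let $r$ be given by Lemma \ref{deform}. We will take $C_1\geq r$.

\medskip\noindent\emph{Step 1: the sets $\cY(e)$.}
Order multi-indices first by length and then lexicographically. For $\gamma\neq0$, let $\gamma^-$ be obtained by subtracting $1$ from the first nonzero entry of $\gamma$.

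If $P(e)\neq0$, put $\cY(e)=\emptyset$. Otherwise, let $\gamma(e)$ be the first multi-index with $\partial^{\gamma(e)}P(e)\neq0$. It exists by Taylor's formula, since the characteristic is zero or exceeds $\deg P$. Put $R_e=\partial^{\gamma(e)^-}P$.

Let $\mathfrak m_e$ be the maximal ideal of $e$. For a tuple $\mathbf Q$ of at most $m$ elements of $\cB_r(R_e)$, and for $1\leq\mu\leq\mu_0$, define
\[
\cS_\mu(e,\mathbf Q)=\{h\in F[z]:\deg h\leq k,\ h\in(\mathbf Q)+\mathfrak m_e^\mu\}.
\]
Let $\cY(e)$ consist of the irreducible components of all the sets $V(\cS_\mu(e,\mathbf Q))$ for which $\cS_\mu(e,\mathbf Q)\neq0$. These are proper subvarieties of $\A^\ell$. By Lemma \ref{degrees}(a), their number and their degrees are bounded in terms of $s,m,d$.

\medskip\noindent\emph{Step 2: the polynomial $G_f$.}
Let $\Gamma_f\subseteq V(P)$. Let $\gamma$ be the first multi-index for which $\partial^\gamma P$ does not vanish identically on $\Gamma_f$. Then $\gamma\neq0$, and $R=\partial^{\gamma^-}P$ satisfies the hypotheses of Lemma \ref{deform}. Let $c$, $\mathbf Q=(Q_1,\ldots,Q_c)$ and $g$ be as in that lemma.

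Define $G_f$ to be the product of $\partial^\gamma P(t,f(t))$ and a nonzero maximal minor of each matrix in (iii), an empty minor being $1$. Then $G_f\neq0$, and
\[
\deg G_f\leq dD+mdrD+md\leq C_1D
\]
for a suitable $C_1$. Call a point $e=(t_0,f(t_0))$ \emph{good} if $G_f(t_0)\neq0$. Good points exist, because $F$ is infinite. At each of them $\gamma(e)=\gamma$, so $R_e=R$. Thus the tuple $\mathbf Q$ is among those used to define $\cY(e)$.

\medskip\noindent\emph{Step 3: vanishing at a point and vanishing along the graph.}
For $\mu\geq1$, put
\[
\cS_\mu=\{h\in F[z]:\deg h\leq k,\ h(t,g(t,\sigma))\in(\sigma)^\mu\}.
\]
These spaces decrease with $\mu$, and they do not depend on a choice of point. We claim that, for every good $e$,
\begin{equation}\label{sandwich}
\cS_\mu\subseteq\cS_\mu(e,\mathbf Q)\subseteq\cS_{\mu-kd}\qquad(kd<\mu\leq\mu_0).
\end{equation}

Write $e=(t_0,f(t_0))$, and let $\mathfrak n$ be the ideal $(t-t_0,\sigma)$ of $F[t,\sigma]$. By (i) and (ii), substituting $z=(t,g(t,\sigma))$ defines a homomorphism
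\[
F[z]\big/\big((\mathbf Q)+\mathfrak m_e^\mu\big)\longrightarrow F[t,\sigma]/\mathfrak n^\mu.
\]
It is surjective, because $(t,\sigma)\mapsto(t,g(t,\sigma))$ has injective differential at $(t_0,0)$. The $Q_i$ vanish at $e$ and have independent differentials there. Hence the dimension of each side is the number of monomials of degree less than $\mu$ in $\ell-c$ variables. The homomorphism is therefore an isomorphism, and
\begin{equation}\label{identify}
\cS_\mu(e,\mathbf Q)=\{h\in F[z]:\deg h\leq k,\ h(t,g(t,\sigma))\in\mathfrak n^\mu\}.
\end{equation}

The first inclusion in \eqref{sandwich} follows at once. For the second, take $h$ in the space \eqref{identify} and expand
\[
h(t,g(t,\sigma))=\sum_\beta h_\beta(t)\sigma^\beta.
\]
Each $h_\beta$ has degree at most $kd$, by (i), and vanishes to order at least $\mu-|\beta|$ at $t_0$. So $h_\beta=0$ whenever $|\beta|<\mu-kd$. This proves \eqref{sandwich}.

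Since $c\geq1$, the dimension computed above is at most $\mu^{\ell-1}$. By \eqref{choosek}, $\cS_{\mu_0}(e,\mathbf Q)\neq0$. Using \eqref{sandwich} at any one good point, we conclude that
\begin{equation}\label{nonzero}
\cS_{(\ell+1)kd}\neq0.
\end{equation}

\medskip\noindent\emph{Step 4: the variety $Y_f$.}
Put $B_i=V(\cS_{ikd})$. By (i) and \eqref{nonzero},
\[
\Gamma_f\subseteq B_1\subseteq B_2\subseteq\cdots\subseteq B_{\ell+1}\subsetneq\A^\ell.
\]
Choose successively an irreducible component $Y_i$ of each $B_i$, with
\[
\Gamma_f\subseteq Y_1\subseteq\cdots\subseteq Y_{\ell+1}.
\]
These $\ell+1$ varieties have dimension less than $\ell$, so $Y_i=Y_{i+1}$ for some $i\leq\ell$. Let $Y_f$ be this common variety.

For every good point $e$, \eqref{sandwich} gives
\[
B_i\subseteq V\big(\cS_{(i+1)kd}(e,\mathbf Q)\big)\subseteq B_{i+1}.
\]
As $Y_f$ is a component of both outer sets, it is a component of the middle one. The space defining the middle set is nonzero, by \eqref{sandwich} and \eqref{nonzero}. Hence $Y_f\in\cY(e)$.
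\end{proof}

\section{Appendix A: Varieties of bounded degree}

We begin with standard facts, valid over any algebraically closed field. Parts (a)--(c) are the B\'ezout inequality and its usual consequences; see \cite{Hei}.

\begin{lemma}\label{degrees}
Let $X,X'\subseteq\A^n$ be closed sets.
\begin{enumerate}[label=(\alph*)]
\item $\deg(X\cap X')\leq\deg X\cdot\deg X'$. A subset of $\A^n$ cut out by polynomials of degree at most $k$ has degree at most $k^n$.
\item $X$ is the zero set of a collection of polynomials of degree at most $\deg X$.
\item The closure of the image of $X$ under a polynomial map of degree at most $k$, where $k\geq1$, has degree at most $k^{\dim X}\deg X$.
\item Over $\overline{\F}_p$, we have $\#(X\cap\F_p^n)\leq p^{\dim X}\deg X$.
\item If $X$ is a variety of degree $\Delta$, its singular points lie in a proper closed subset of $X$ of degree at most $n\Delta^2$.
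\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (d) and (e)]
For (d), we may assume that $X$ is irreducible and of positive dimension. Some coordinate is nonconstant on $X$. Slice $X$ by the $p$ hyperplanes on which this coordinate lies in $\F_p$, and use (a) and induction on the dimension.

For (e), let $w=\dim X$; we may assume $w<n$. After reordering, $x_1,\ldots,x_w$ is a separating transcendence basis for the function field of $X$. For $i>w$, let $h_i(x_1,\ldots,x_w,x_i)$ be the irreducible relation among these coordinates on $X$. By (c), it has degree at most $\Delta$. By separability, $\partial h_i/\partial x_i$ does not vanish identically on $X$. The Jacobian criterion shows that $X$ is smooth away from the zeros of $\prod_{i>w}\partial h_i/\partial x_i$. Now apply (a).
\end{proof}

The next lemma converts an algebraic obstruction into a linear one. Here $\rho$ refers to $\Phi(x,t)=\pi_tx$.

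\begin{lemma}\label{tangent}
Let $X\subseteq\A^n$ be a variety over $\overline{\F}_p$ of degree at most $\Delta$. There is a subspace $W\subseteq\F_p^n$ such that
\[
\rk W\leq\rho(X),\qquad\#(X\cap\F_p^n)\leq C(n,\Delta)\,p^{\dim W}.
\]
\end{lemma}

\begin{proof}
We use induction on $\dim X$. If $X$ has no $\F_p$-points, take $W=0$.

Suppose first that $X$ is stable under Frobenius and has a smooth point $x\in\F_p^n$. Then the tangent space $T_xX$ is spanned by a subspace $W\subseteq\F_p^n$ of dimension $\dim X$, and Lemma \ref{degrees}(d) gives the second inequality. For general $t\in\A^s$, the image $\pi_t(X)$ lies in a fiber of $\Sigma(X)\to\A^s$ of dimension $\rho(X)$. So the differential of $\pi_t|_X$ has rank at most $\rho(X)$ at a general point of $X$. By semicontinuity, the same holds at every smooth point, including $x$. Thus $\rk W\leq\rho(X)$.

Otherwise, $X\cap\F_p^n$ lies either in the intersection of $X$ with a different Frobenius conjugate, or in the singular locus of $X$. By Lemma \ref{degrees}(a) and (e), it lies in a proper closed subset of $X$ of degree at most $n\Delta^2$. Apply the inductive hypothesis to a component $X'$ of this subset having the most $\F_p$-points, and note that $\rho(X')\leq\rho(X)$.
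\end{proof}

\section{Appendix B: Deforming a graph inside a hypersurface}

It remains to prove Lemma \ref{deform}. We pass to an ultraproduct of characteristic zero, where derivations extend along any field extension. The deformation will be the Taylor series of $f$ with respect to a commuting family of derivations.

\begin{proof}[Proof of Lemma \ref{deform}]
Suppose that the lemma is false for some $s,m,d,\mu_0$. For each $r$, choose a counterexample $(F_r,D_r,R_r,f_r)$. In particular, $F_r$ has characteristic zero or greater than $rD_r$. Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers, and form
\[
\mathbb K=\prod_rF_r\big/\mathcal U,\qquad
\mathbb L=\prod_rF_r(t)\big/\mathcal U,\qquad
\mathbb P=\prod_rF_r[z]\big/\mathcal U.
\]
Then $\mathbb K\subseteq\mathbb L$ are fields of characteristic zero. The field $\mathbb L$ carries commuting derivations $\partial_a=\partial/\partial t_a$ for $1\leq a\leq s$, and the ring $\mathbb P$ carries the derivations $\partial/\partial z_i$.

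The $R_r$ define an element $R\in\mathbb P$. The $f_r$ define a polynomial map $f$ over $\mathbb K$ of degree at most $d$. Let $x$ be the finite tuple of coefficients of $f$. Substituting $z=(t,f_r(t))$ in each factor gives a ring homomorphism $\mathbb P\to\mathbb L$, which we write as $Q\mapsto\overline Q$.

\medskip\noindent\emph{Step 1: the equations.}
Let $\cB$ be the subring of $\mathbb P$ generated over $\mathbb Z$ by the $z_i$ and all the derivatives $\partial^\gamma R$, $\gamma\in\mathbb Z_{\geq0}^\ell$. It is closed under differentiation. Put
\[
\mathfrak p=\{Q\in\cB:\overline Q=0\}.
\]
Let $L_0\subseteq\mathbb L$ be the field generated by the $\overline Q$ with $Q\in\cB$, and let $L=L_0(x)$.

Let $c$ be the dimension of the span of the vectors $\overline{\nabla_yQ}\in L_0^m$, for $Q\in\mathfrak p$. Choose $Q_1,\ldots,Q_c\in\mathfrak p$ for which these vectors are independent. We have $c\geq1$. Indeed, $R\in\mathfrak p$, and differentiating $\overline R=0$ in $t$ shows that $\overline{\nabla_yR}=0$ would force $\overline{\nabla R}=0$. The space
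\[
\Theta=\{v\in L_0^m:\overline{\nabla_yQ}\cdot v=0\text{ for all }Q\in\mathfrak p\}
\]
has dimension $m-c$.

\medskip\noindent\emph{Step 2: admissible derivations.}
Call a derivation $\eta:L\to L$ \emph{admissible} if it obeys the chain rule
\begin{equation}\label{chain}
\eta\,\overline Q=\sum_{i=1}^\ell\overline{\partial Q/\partial z_i}\cdot\eta\,\overline{z_i}\qquad\text{for all }Q\in\cB.
\end{equation}
Each $\partial_a$ obeys this rule and kills $x$, so it preserves $L$ and is admissible. The commutator of two admissible derivations is admissible. To see this, apply \eqref{chain} twice and use the symmetry of second derivatives.

Let $\mathcal D$ be the $L$-vector space of admissible derivations that kill $t_1,\ldots,t_s$. For $\eta\in\mathcal D$ we have $\eta\,\overline y=(\eta f)(t)$, where $\eta f$ is obtained by applying $\eta$ to the coefficients of $f$. By \eqref{chain}, an element of $\mathcal D$ is therefore determined by its values on $x$.

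Every $v\in\Theta$ has the form $(\eta f)(t)$ with $\eta\in\mathcal D$. Indeed, the rule $\overline Q\mapsto\overline{\nabla_yQ}\cdot v$ is well defined on $\cB/\mathfrak p$, by the definition of $\Theta$, and it is a derivation with values in $L_0$. It extends to the fraction field $L_0$. As the characteristic is zero, it extends further to a derivation $\eta$ of $L$. This extension kills $t$, sends $\overline y$ to $v$, and satisfies \eqref{chain}.

\medskip\noindent\emph{Step 3: a commuting basis.}
Since $\eta\mapsto\eta x$ is $L$-linear and injective on $\mathcal D$, there are a basis $\eta_1,\ldots,\eta_w$ of $\mathcal D$ and entries $x_1,\ldots,x_w$ of $x$ such that
\[
\eta_ix_j=\delta_{ij}\qquad(1\leq i,j\leq w).
\]
An element of $\mathcal D$ that kills $x_1,\ldots,x_w$ is zero. The commutators $[\eta_i,\eta_j]$ and $[\partial_a,\eta_i]$ are admissible, and they kill $t$ and $x_1,\ldots,x_w$. Hence
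\[
[\eta_i,\eta_j]=0,\qquad[\partial_a,\eta_i]=0.
\]
It follows that, for each multi-index $\beta$, every entry of $\eta^\beta x$ is killed by all the $\partial_a$.

We claim that these entries lie in $\mathbb K$. Any element of $L$ is a rational expression in finitely many generators. It is therefore represented by fractions $u_r/v_r$ in lowest terms, with $\deg u_r,\deg v_r\leq C'D_r$ for some $C'$ independent of $r$. If the element is killed by all the $\partial_a$, then $v_r\partial_au_r=u_r\partial_av_r$ for $\mathcal U$-almost all $r$. By coprimality and comparison of degrees, $\partial_au_r=\partial_av_r=0$. For $r>C'$, the characteristic of $F_r$ is zero or exceeds these degrees, so $u_r$ and $v_r$ are constant. This proves the claim.

\medskip\noindent\emph{Step 4: the deformation.}
By Step 2, the vectors $(\eta_if)(t)$ span a space of dimension at least $m-c$ over $L$. Renumber the $\eta_i$ so that the first $m-c$ of these vectors are independent. With $\beta$ ranging over $\mathbb Z_{\geq0}^{m-c}$, define
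\[
g(t,\sigma)=\sum_{|\beta|<\mu_0}\frac{\sigma^\beta}{\beta!}\,(\eta^\beta f)(t).
\]
By Step 3, this is a polynomial map with coefficients in $\mathbb K$. It has degree at most $d$ in $t$, it equals $f$ at $\sigma=0$, and $\partial_\sigma g(t,0)$ has rank $m-c$. Choose representatives $g_r$ over $F_r$ with the same degree bounds.

For $Q\in\cB$ and $|\beta|<\mu_0$, we have the identity in $\mathbb L$
\begin{equation}\label{taylor}
\partial_\sigma^\beta\big[Q(t,g(t,\sigma))\big]_{\sigma=0}=\eta^\beta\,\overline Q,
\end{equation}
where the left side is computed in each factor. Indeed, repeated use of the ordinary chain rule expresses the left side as a universal polynomial in the quantities $\overline{\partial_y^\gamma Q}$ and $\partial_\sigma^{\beta'}g(t,0)$, with $\beta'\leq\beta$. Repeated use of \eqref{chain} expresses the right side as the same polynomial in $\overline{\partial_y^\gamma Q}$ and $\eta^{\beta'}\overline y$. Finally,
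\[
\partial_\sigma^{\beta'}g(t,0)=(\eta^{\beta'}f)(t)=\eta^{\beta'}\overline y.
\]

For $Q=Q_i$, the right side of \eqref{taylor} is zero. We have now verified finitely many identities, and the nonvanishing of two minors, in the ultraproduct. They hold simultaneously in $\mathcal U$-almost every factor. Each $Q_i$ is a fixed integer polynomial in $z$ and finitely many derivatives of $R$, so its $r$-th representative lies in $\cB_r(R_r)$ for all large $r$. For large $r$, the numbers $\beta!$ with $|\beta|<\mu_0$ are also invertible in $F_r$. Hence (i), (ii) and (iii) hold for some $(F_r,D_r,R_r,f_r)$, contrary to its choice.
\end{proof}

\end{document}
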